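# Sharpness of the Minkowski–Hlawka bound and the gap between lattice and translative packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every packing by translates of a symmetric convex body bounds the integral of the positive definite functions supported in that body. How poor can the best lattice packing be, and how much is gained by allowing arbitrary translations? We answer both questions to exponential order. There are symmetric convex bodies in $\mathbb R^d$ whose lattice packing density is at most $2^{-d}e^{O(\sqrt{d\log d})}$, so the base $1/2$ in the Minkowski–Hlawka theorem is best possible. There are also symmetric convex polytopes with lattice packing density $2^{-d+o(d)}$ and translative packing density $2^{-o(d)}$. Hence the largest ratio of the two densities is $2^{d-o(d)}$. For star bodies we show that the Minkowski–Hlawka theorem is sharp up to a factor $O(d^2\log d)$.

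## §1. Introduction

### 1.1 Two problems on packing

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded open set with $0\in\Omega=-\Omega$. Call $\Lambda\subset\mathbb R^d$ *admissible* if $(\Lambda-\Lambda)\cap\Omega=\{0\}$. Write $\rho(\Omega)$ for the supremum of the upper densities of admissible sets, and $\rho_1(\Omega)$ for the supremum over admissible lattices.

The Turán constant $\mathcal T(\Omega)$ is the supremum of $\int f$ over continuous positive definite $f$ with $f(0)=1$ and $\operatorname{supp}f\subset\Omega$. Arestov and Berdysheva [1] computed it for convex lattice tiles. Kolountzakis and Révész [12, Theorems 3 and 6] passed from lattices to arbitrary admissible sets, and their proofs give
$$
\mathcal T(\Omega)\le\frac1{\rho(\Omega)}\le\frac{|\Omega|}2 .\tag{1}
$$
This leads to two questions, both of long standing in the geometry of numbers [6, 20].

> How small can $\rho_1(\Omega)$ be when the volume of $\Omega$ is prescribed? How much larger than $\rho_1(\Omega)$ can $\rho(\Omega)$ be?

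The main case is that of convex $\Omega$. Admissibility then means that the sets $\frac12\Omega+\lambda$ are disjoint, so
$$
\delta(\Omega)=2^{-d}|\Omega|\,\rho(\Omega),\qquad \delta_1(\Omega)=2^{-d}|\Omega|\,\rho_1(\Omega)
$$
are the translative and the lattice packing densities of $\Omega$.

### 1.2 Previous work

A *star body* is a set $\{r\xi:|\xi|=1,\ 0\le r<R(\xi)\}$ with $R$ positive and continuous. The Minkowski–Hlawka theorem (see [6]) gives $\rho_1(\Omega)|\Omega|\ge2\zeta(d)$ for every symmetric star body. In the convex case, therefore,
$$
2^{1-d}\le\delta_1(\Omega)\le\delta(\Omega)\le1.\tag{2}
$$
Schmidt [23] replaced $2\zeta(d)$ by $cd$, and Klartag [10] obtained $cd^2$ for the Euclidean ball. For some bodies, such as the $\ell_p$ balls with $p>2$, exponential improvements are known [4].

As far as we know, no published result excludes an exponential improvement for all symmetric convex bodies, or even for all star bodies. The strongest obstruction has been the Euclidean ball. Its packing density is at most $2^{-(0.599\ldots+o(1))d}$ by Kabatiansky and Levenshtein [9]. The exponent was recently raised to $0.6044\ldots$ by the asymptotic evaluation [15] of the Cohn–Elkies bound [3]; see also the account in [22].

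On the second question, $\delta=\delta_1$ for convex bodies in the plane [19]. In every dimension, a convex body that tiles by translations also tiles with a lattice [14, 26]. The latter statement fails for star bodies [25].

The corresponding questions for coverings have recently been studied in [16, 17]. Every convex body has a lattice covering of density $O(d\log d)$, and some symmetric convex bodies have no translative covering of smaller order. For coverings, then, the restriction to lattices costs at most a polynomial factor.

For the present state of the Turán problem and its relation to packing, see [11, 18].

### 1.3 Periodic forms of the problem

Call a set *$M$-periodic* if it is a union of at most $M$ cosets of a lattice of full rank. Let $\rho_M(\Omega)$ be the supremum of the densities of admissible $M$-periodic sets, and put $\delta_M(\Omega)=2^{-d}|\Omega|\rho_M(\Omega)$. For $M=1$ this agrees with the notation above.

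Throughout, $C,C_0,C_1$ are absolute constants and logarithms are natural.

### 1.4 New results

Our main result says that one body can attain both ends of (2), to exponential order.

**Theorem 1.** *For all large $d$ there is a symmetric open convex polytope $\Omega\subset\mathbb R^d$ with*
$$
\delta(\Omega)\ge\exp\big(-Cd^{5/6}\sqrt{\log d}\big),\qquad
\delta_1(\Omega)\le2^{-d}\exp\big(Cd^{5/6}\sqrt{\log d}\big).
$$
*Moreover, for each $\gamma>0$ there is $c>0$ such that, for all large $d$, some symmetric open convex polytope satisfies $\delta(\Omega)\ge e^{-\gamma d}$ and $\delta_M(\Omega)\le2^{-d}e^{\gamma d}$ with $M=\lfloor e^{cd}\rfloor$.*

Together with (2), this determines both exponential rates.

**Corollary 1.** *As $\Omega$ ranges over the symmetric convex bodies in $\mathbb R^d$,*
$$
\lim_{d\to\infty}\Big(\inf_\Omega\delta_1(\Omega)\Big)^{1/d}=\frac12,
\qquad
\lim_{d\to\infty}\Big(\sup_\Omega\frac{\delta(\Omega)}{\delta_1(\Omega)}\Big)^{1/d}=2 .
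$$

If only the lattice density is of interest, the error term can be reduced.

**Theorem 2.** *There are symmetric convex bodies $\Omega\subset\mathbb R^d$ with*
$$
\delta_1(\Omega)\le2^{-d}\exp\big((2+o(1))\sqrt{d\log d}\big).
$$

For these bodies Minkowski's convex body theorem holds with $\exp((2+o(1))\sqrt{d\log d})$ in place of $2^d$. Without convexity the factor becomes polynomial.

**Theorem 3.** *For every $d\ge2$ there is a symmetric star body $\Omega\subset\mathbb R^d$ with*
$$
\rho_1(\Omega)\,|\Omega|\le Cd^2\log d .
$$

Thus a bound valid for all star bodies can exceed Klartag's bound for the ball by at most a logarithmic factor. Finally, the exponent in Theorem 2 is typical of random polytopes.

**Theorem 4.** *Let $u_1,\dots,u_N$ be independent uniform points of the unit sphere of $\mathbb R^d$, where $\log N/\log d\to\infty$ and $\log N/d\to0$. Let $\Omega$ be the interior of $\operatorname{conv}\{\pm u_j\}$. Then $\delta_1(\Omega)^{1/d}\to1/2$ in probability.*

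The bodies in Theorems 1 and 2 are Minkowski sums of a cube or a ball with the symmetric convex hull of $O(d^2\log d)$ of its points. In §3 we show that random points obstruct all dense lattices at once, and we deduce Theorems 2–4. In §4 we construct a non-lattice packing that evades the obstruction and prove Theorem 1. In §5 we return to the Turán constant.

Several ingredients are classical. Section 3 combines Blichfeldt's pigeonhole principle [2] with the random construction of $\varepsilon$-nets [7]. The use of random convex hulls as extremal examples goes back to Gluskin [5]. Section 4 uses the greedy Gilbert–Varshamov argument, together with concentration of measure in the spirit of the constructions of Kříž [13] and Ruzsa [21].

## §2. Preliminaries

### 2.1 Separated sets

Let $H$ be a compact symmetric convex body, with norm $\|\cdot\|$. If the points of $X\subset RH$ have mutual distances greater than $\eta$, the sets $x+\frac\eta2H$ are disjoint and lie in $(R+\frac\eta2)H$. Hence
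$$
\#X\le(1+2R/\eta)^d.\tag{3}
$$
By taking a maximal $\eta/2$-separated set, we can partition $RH$ into at most $(1+4R/\eta)^d$ cells of diameter at most $\eta$.

### 2.2 Counting lattices

At most $I^{2k}$ lattices in $\mathbb R^k$ contain $\mathbb Z^k$ with index $I$. Indeed, their duals are the sublattices of $\mathbb Z^k$ of index $I$. By the Hermite normal form, the number of these is
$$
\sum_{a_1\cdots a_k=I}a_2a_3^2\cdots a_k^{k-1},
$$
a sum of at most $I^k$ terms, each at most $I^k$.

### 2.3 Two inequalities

Let $B$ be the closed Euclidean unit ball and $\sigma$ the uniform probability measure on its boundary. Urysohn's inequality (see [24]) states that a convex body $K$ with support function $h_K$ satisfies
$$
|K|\le|B|\Big(\int h_K\,d\sigma\Big)^d.\tag{4}
$$
If $P=\operatorname{conv}\{\pm x_1,\dots,\pm x_N\}$ with $x_j\in B$, then
$$
\int h_P\,d\sigma\le\sqrt{2\log(2N)/d}.\tag{5}
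$$
To see this, note that $\int\xi_1^{2k}\,d\sigma\le(2k-1)!!/d^k$, so $\int e^{s\langle\xi,x_j\rangle}d\sigma\le e^{s^2/(2d)}$. Jensen's inequality gives $s\int h_P\,d\sigma\le\log(2N)+s^2/(2d)$, and we optimize over $s>0$.

We also use Hoeffding's inequality [8]. If $Y$ is a sum of $d$ independent random variables, each with values in an interval of length at most $n$, then
$$
\mathbb P\big(|Y-\mathbb EY|>\tau\big)\le2\exp\big(-2\tau^2/(dn^2)\big).\tag{6}
$$

## §3. Upper bound for lattice and periodic packings

### 3.1 Proof of the main bound

Fix a compact symmetric convex body $H\subset\mathbb R^d$, with norm $\|\cdot\|$, and an integer $M\ge1$.

**Proposition 1.** *There is an absolute constant $C_0$ with the following property. Let $N\ge C_0d(d+M)\log d$, let $x_1,\dots,x_N$ be independent uniform points of $H$, and put $x_0=0$. With probability at least $1-2^{-N/2}$, every $M$-periodic set of density at least $2/|H|$ has two distinct points whose difference lies in*
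$$
S=\bigcup_{j=0}^N\Big(\big(1+\tfrac1d\big)H-x_j\Big).
$$
*In that event $\rho_M(\Omega)\le2/|H|$ for every $\Omega\supset S$.*

We first treat a single periodic set, and then show that only a limited number of such sets need to be considered.

**Lemma 1.** *Every $M$-periodic set of density at least $2/|H|$ has a translate $\Lambda$ with $0\in\Lambda$ and*
$$
\big|\{x\in H:\ x+\lambda\in H\text{ for some }\lambda\in\Lambda\setminus\{0\}\}\big|\ge|H|/2.\tag{7}
$$

*Proof.* Write the set as $\Lambda_0=L+\{t_1,\dots,t_m\}$, where $L$ is a lattice and the cosets are distinct. Its density is $m/\det L$. Put
$$
E_i=\{x\in H:\ x+\lambda\notin H\text{ for all }\lambda\in(\Lambda_0-t_i)\setminus\{0\}\}.
$$
The sets $E_i-t_i+\ell$, for $1\le i\le m$ and $\ell\in L$, are pairwise disjoint. Indeed, suppose $x-t_i+\ell=x'-t_k+\ell'$ with $x\in E_i$ and $x'\in E_k$. Then $x+\lambda=x'\in H$, where
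$$
\lambda=t_k+\ell-\ell'-t_i\in\Lambda_0-t_i.
$$
The definition of $E_i$ forces $\lambda=0$, so $i=k$ and $\ell=\ell'$.

It follows that $\sum_i|E_i|\le\det L$. For some $i$ we therefore have $|E_i|\le\det L/m\le|H|/2$, and we take $\Lambda=\Lambda_0-t_i$. ∎

Let $\mathcal A$ be the family of $M$-periodic sets that contain $0$, satisfy (7), and have all distances between distinct points greater than $1$.

**Lemma 2.** *The family $\mathcal A$ can be divided into at most $2^{C_1d(d+M)\log d}$ classes so that the following holds. If $\Lambda,\Lambda'$ are in the same class and $\lambda\in\Lambda\cap2H$, then $\|\lambda-\lambda'\|\le1/d$ for some $\lambda'\in\Lambda'$.*

*Proof.* For each $\Lambda\in\mathcal A$ fix a lattice $L$ such that $\Lambda$ is a union of at most $M$ cosets of $L$. Since $0\in\Lambda$, we have $L\subset\Lambda$, so the points of $L$ have mutual distances greater than $1$.

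Let $k\ge0$ be the dimension of the span of the finite set $L\cap4H$. Choose $v_1,\dots,v_k\in L\cap4H$ spanning a parallelepiped of maximal $k$-dimensional volume. Every $v\in L\cap4H$ then has the form
$$
v=\sum_{i=1}^kc_iv_i,\qquad|c_i|\le1,\tag{8}
$$
because replacing $v_i$ by $v$ multiplies that volume by $|c_i|$.

Consider the lattice of coefficients
$$
\Gamma=\Big\{c\in\mathbb R^k:\ \sum_ic_iv_i\in L\Big\}\supset\mathbb Z^k .
$$
The index of $\mathbb Z^k$ in $\Gamma$ is the number of points of $\Gamma\cap[0,1)^k$. These correspond to distinct points of $L\cap4dH$, so by (3) the index is at most $I_0=(1+8d)^d$. By §2.2 there are at most $I_0^{2d+1}$ possibilities for $\Gamma$, for each $k$.

Next, in every coset of $L$ that lies in $\Lambda$ and meets $2H$, choose a point of $2H$. Call these points $w_1,\dots,w_m$, where $1\le m\le M$.

Put $\eta=1/(d(d+1))$ and fix a partition of $4H$ into at most $(1+16/\eta)^d$ cells of diameter at most $\eta$. The class of $\Lambda$ is specified by $k$, $m$, $\Gamma$, and the ordered list of cells containing $v_1,\dots,v_k,w_1,\dots,w_m$. The number of classes is at most
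$$
(d+1)\,M\,I_0^{2d+1}\,(1+16/\eta)^{d(d+M)}\le2^{C_1d(d+M)\log d}.
$$

Suppose $\Lambda'$ is in the class of $\Lambda$, and mark its data with primes. Any $\lambda\in\Lambda\cap2H$ equals $w_j+v$ for some $j$ and some $v\in L\cap4H$. Write $v$ as in (8). Then $c\in\Gamma=\Gamma'$, so
$$
\lambda'=w_j'+\sum_ic_iv_i'
$$
belongs to $\Lambda'$. Moreover $\|\lambda-\lambda'\|\le(k+1)\eta\le1/d$. ∎

*Proof of Proposition 1.* Take $C_0=2C_1$. Before sampling the points, choose one representative from each class of Lemma 2. For a representative $\Lambda$, condition (7) shows that with probability at least $1-2^{-N}$,
$$
x_j+\lambda\in H\quad\text{for some }1\le j\le N\text{ and some }\lambda\in\Lambda\setminus\{0\}.\tag{9}
$$
There are at most $2^{N/2}$ classes. Hence with probability at least $1-2^{-N/2}$ all representatives satisfy (9). Assume that they do.

Let $\Lambda'$ be $M$-periodic, of density at least $2/|H|$. If two distinct points of $\Lambda'$ are at distance at most $1$, their difference lies in $H\subset S$. Otherwise Lemma 1 allows us to translate $\Lambda'$ into $\mathcal A$, which does not change its differences.

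Let $\Lambda$ represent the class of $\Lambda'$, and take $j,\lambda$ as in (9). Then $\lambda\in H-x_j\subset2H$, so Lemma 2 gives $\lambda'\in\Lambda'$ with $\|\lambda-\lambda'\|\le1/d$. Thus $\lambda'\in S$, and $\lambda'\ne0$ because $\|\lambda\|>1$. The required points are $\lambda'$ and $0$. ∎

In §3.2, §3.3 and §4.2 we take
$$
N=\lceil C_0d(d+M)\log d\rceil,\qquad P=\operatorname{conv}\{\pm x_1,\dots,\pm x_N\},\tag{10}
$$
with points $x_j\in H$ for which the conclusion of Proposition 1 holds.

### 3.2 Star bodies

*Proof of Theorem 3.* Take $M=1$ and any $H$. Let $U$ be the interior of $(1+2/d)H$, and put
$$
\Omega=\bigcup_{j=0}^N\big((U+x_j)\cup(U-x_j)\big).
$$
This is a finite union of bounded open convex sets containing $0$, so it is a star body. It is symmetric and contains $S$. Since $|\Omega|\le e^2(2N+1)|H|$ and $\rho_1(\Omega)\le2/|H|$, we obtain
$$
\rho_1(\Omega)|\Omega|\le2e^2(2N+1)\le Cd^2\log d.\qquad∎
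$$

### 3.3 Convex bodies

*Proof of Theorem 2.* Take $M=1$ and $H=B$. Let $\Omega$ be the interior of $(1+2/d)B+P$. It contains $S$, so $\rho_1(\Omega)\le2/|B|$. By (4) and (5),
$$
\frac{|\Omega|}{|B|}\le\Big(1+\frac2d+\sqrt{\frac{2\log(2N)}d}\Big)^d\le\exp\big(2+\sqrt{2d\log(2N)}\big).
$$
Therefore $\delta_1(\Omega)\le2^{1-d}\exp\big(2+\sqrt{2d\log(2N)}\big)$. Finally, $\log(2N)=(2+o(1))\log d$. ∎

### 3.4 Random polytopes

*Proof of Theorem 4.* Let $K=\operatorname{conv}\{\pm u_j\}$, and define $t\in(0,1)$ by $(1-t^2)^{d/2}=d^4/N$. The assumptions on $N$ give
$$
t=(1+o(1))\sqrt{2\log N/d},\qquad t\to0,\qquad td\to\infty.
$$

We first find a ball inside $K$. Let $\kappa_d=|B|$, so that $\kappa_d\le2\kappa_{d-1}$. The area of a spherical cap is at least that of its flat base. Hence for each unit vector $\xi$,
$$
\sigma\{u:\langle u,\xi\rangle\ge t\}\ge\frac{\kappa_{d-1}}{d\kappa_d}(1-t^2)^{(d-1)/2}\ge\frac{d^3}{2N}.
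$$
By (3) the sphere has a $1/d$-net with at most $(2d+1)^d$ points. With probability at least $1-(2d+1)^de^{-d^3/2}$ we have $h_K\ge t$ on this net. Since $h_K$ is $1$-Lipschitz, it then follows that $K\supset rB$, where $r=t-1/d$.

Put $s=r(1-r)/(1+2/d)$ and $H=sB$. Let $y_1,\dots,y_N\in[0,1]$ have density $d\,y^{d-1}$ and be independent of each other and of the $u_j$. The points $x_j=sy_ju_j$ are independent and uniform in $H$, and they lie in $rK$. When $K\supset rB$, we have
$$
(1+2/d)H-x_j\subset(1-r)K+rK=K\qquad(0\le j\le N),
$$
so $S\subset\Omega$. For large $d$, Proposition 1 applies with $M=1$. Thus $\rho_1(\Omega)\le2/|H|$ with probability tending to $1$.

By (4) and (5),
$$
|\Omega|\le\big(2\log(2N)/d\big)^{d/2}|B|=(1+o(1))^d|H|.
$$
Hence $\delta_1(\Omega)\le(1/2+o(1))^d$ with probability tending to $1$. The opposite inequality is contained in (2). ∎

## §4. Lower bound for translative packings

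### 4.1 Packing an enlarged cube

Let $Q=[-1,1]^d$. The next result holds for arbitrary points of $Q$.

**Proposition 2.** *There is an absolute constant $\theta_0>0$ with the following property. Let $x_1,\dots,x_N\in Q$, let $P=\operatorname{conv}\{\pm x_j\}$, and let $\Omega$ be the interior of $(1+2/d)Q+P$. If $\theta=\log(4N)/d\le\theta_0$, then*
$$
\rho(\Omega)\ge\tfrac1{15}\,e^{-11\varepsilon d},\qquad\text{where }\ \varepsilon=\theta^{1/6}\big(\log(1/\theta)\big)^{1/3}.
$$

We shall take a subset of a slightly dilated copy of $\mathbb Z^d$. A forbidden difference turns out either to have small support or to correlate strongly with some $x_j$. A greedy choice removes differences of the first kind, and concentration inside a box removes those of the second kind.

*Proof.* Put $\beta=3\varepsilon/\log(1/\theta)=3\sqrt\theta/\varepsilon^2$. Choose $\theta_0$ so small that
$$
\varepsilon\le1,\qquad\theta\le\beta\le1,\qquad\log(1/\theta)\ge1
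$$
whenever $0<\theta\le\theta_0$. Set
$$
n=\lceil1/\varepsilon\rceil\le2/\varepsilon,\qquad\tau=nd\sqrt{\theta/2},\qquad a=1+2/d+\varepsilon .
$$

*Construction.* Let $b$ be the centre of the box $\{1,\dots,n\}^d$, and let
$$
A_0=\big\{u\in\{1,\dots,n\}^d:\ |\langle u-b,x_j\rangle|\le\tau\text{ for all }1\le j\le N\big\}.
$$
By (6), a uniform point of the box violates a given one of these conditions with probability at most $2e^{-\theta d}=1/(2N)$. Hence $\#A_0\ge n^d/2$.

Write $\operatorname{wt}(z)$ for the number of nonzero coordinates of $z$, and let
$$
D=\{z\in\{-1,0,1\}^d:\ \operatorname{wt}(z)\le\beta d\}.
$$
Since $\beta\le1$,
$$
\#D\le\beta^{-\beta d}\sum_{z\in\{-1,0,1\}^d}\beta^{\operatorname{wt}(z)}
=\beta^{-\beta d}(1+2\beta)^d
\le e^{\beta d(2+\log(1/\theta))}\le e^{9\varepsilon d}.
$$
Let $A$ be a maximal subset of $A_0$ with $(A-A)\cap D=\{0\}$. Then $A_0\subset A+D$, so $\#A\ge\frac12n^de^{-9\varepsilon d}$. Define
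$$
\Lambda=a\big(A+(n+1)\mathbb Z^d\big).
$$
Its density is
$$
\frac{\#A}{a^d(n+1)^d}\ge\frac12\,e^{-9\varepsilon d}\,e^{-2-\varepsilon d}\,e^{-d/n}\ge\frac1{15}e^{-11\varepsilon d}.
$$

*Admissibility.* Suppose that $az\in\Omega$, where $z=u-u'+(n+1)k$ with $u,u'\in A$ and $k\in\mathbb Z^d$. We must show that $z=0$.

Since $\Omega\subset(2+2/d)Q$ and $2a>2+2/d$, we have $z\in\{-1,0,1\}^d$. If some $k_i$ were nonzero, then $|z_i|\ge(n+1)-(n-1)=2$. Thus $k=0$ and $z=u-u'$. By the definition of $A_0$,
$$
|\langle z,x_j\rangle|\le2\tau\qquad(1\le j\le N).\tag{11}
$$

Write $az=q+p$ with $q\in(1+2/d)Q$ and $p\in P$. Whenever $z_i\neq0$,
$$
z_ip_i=a-z_iq_i\ge\varepsilon .
$$
The point $p$ is a convex combination of the $\pm x_j$. Summing over $i$ and using (11), we get
$$
\varepsilon\operatorname{wt}(z)\le\langle z,p\rangle\le2\tau .
$$
Hence $\operatorname{wt}(z)\le2\sqrt{2\theta}\,d/\varepsilon^2\le\beta d$. So $z\in(A-A)\cap D$, and $z=0$. ∎

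### 4.2 Proof of Theorem 1

Apply Proposition 1 with $H=Q$, and take $N$ and $P$ as in (10). Let $\Omega$ be the interior of the polytope $(1+2/d)Q+P$. It contains $S$. Provided that $\theta=\log(4N)/d\le\theta_0$, Propositions 1 and 2 give
$$
\rho_M(\Omega)\le2^{1-d},\qquad\rho(\Omega)\ge\tfrac1{15}e^{-11\varepsilon d}.\tag{12}
$$
Since $|\Omega|\ge2^d$ and $\delta(\Omega)\le1$, it follows that
$$
\delta(\Omega)\ge\tfrac1{15}e^{-11\varepsilon d},\qquad
\delta_M(\Omega)=\delta(\Omega)\frac{\rho_M(\Omega)}{\rho(\Omega)}\le30\cdot2^{-d}e^{11\varepsilon d}.
$$

For $M=1$ we have $\theta=(2+o(1))\log d/d$, so $\varepsilon d=O(d^{5/6}\sqrt{\log d})$. This proves the first assertion.

For $M=\lfloor e^{cd}\rfloor$ we have $\theta\to c$. The second assertion follows on choosing $c<\theta_0$ so small that $11c^{1/6}(\log(1/c))^{1/3}<\gamma$. ∎

## §5. Comparison of the packing bounds

### 5.1 The Turán constant

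Let $\Omega$ be the polytope of §4.2, with $M=1$. Autocorrelations of compact subsets of $\frac12\Omega$ show that $\mathcal T(\Omega)\ge2^{-d}|\Omega|$. Together with (1) and (12), this gives
$$
1\le2^{-d}|\Omega|\le\mathcal T(\Omega)\le\frac1{\rho(\Omega)}\le e^{o(d)},
\qquad\text{whereas}\qquad\frac1{\rho_1(\Omega)}\ge2^{d-1}.
$$
So the packing bound of [12] determines $\mathcal T(\Omega)$ up to a subexponential factor. The same bound restricted to lattices improves the trivial estimate $\mathcal T(\Omega)\le|\Omega|=2^{d+o(d)}$ only by a subexponential factor. For this convex body, the whole exponential gain comes from allowing arbitrary translation sets.

### 5.2 Sharpness

The second limit in Corollary 1 is unchanged if non-symmetric convex bodies are admitted. A set of translates of $K$ is a packing exactly when the same translates of $\frac12(K-K)$ form a packing, so the ratio of the two densities is the same for both bodies.

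By Theorem 3 and Schmidt's bound, the best constant in the Minkowski–Hlawka theorem for symmetric star bodies lies between $cd$ and $Cd^2\log d$. We have not determined its exact order.

Our results give no new bound for the Euclidean ball. They also leave open whether some symmetric convex body has *translative* packing density $2^{-d+o(d)}$.
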